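\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}
\title{The length of asymptotic paths of quasiregular mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hthm}{Hirsch's Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We show that a quasiregular mapping of $\R^n$ with an essential singularity at infinity grows faster than every power of $|x|$ along a path whose length in the ball of radius $r$ is $O(r(\log\log M(r,f))^{1-1/n})$. In each dimension we construct a mapping of finite order for which this cannot be improved. This settles the path problem of Hayman and Erd\H{o}s for quasiregular mappings in space. We also obtain a sharp logarithmic bound for the length of paths on which a subharmonic or $\A$-subharmonic function stays positive.
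\end{abstract}

\maketitle

\section{Introduction}
Let $f:\R^n\to\R^n$, $n\geq2$, be a quasiregular mapping of \textit{transcendental type}, meaning that $f$ has no finite or infinite limit at infinity. We write
\[
M(r,f)=\max_{|x|=r}|f(x)|
\]
and say that $f$ has \textit{finite order} if $\log\log M(r,f)=O(\log r)$. An \textit{asymptotic path} is a locally rectifiable path $\Gamma$ along which $f\to\infty$. The length of the part of $\Gamma$ in $\{|x|<r\}$ is denoted by $\ell(r,\Gamma)$.

For entire functions in the plane, asymptotic paths exist by Iversen's theorem. Lewis, Rossi and Weitsman \cite{LRW}, extending results of Huber \cite{Hu} and Talpur \cite{Ta}, found one on which $f$ outgrows every power of $|z|$ and every negative power of $|f|$ is integrable. Erd\H{o}s \cite[Problem 2.41]{HL} asked for a path with $\ell(r,\Gamma)$ as small as possible, and for an estimate of this length in terms of $M(r,f)$. Hayman had conjectured that $O(r)$ is attainable when the order is finite. That was disproved by Gol'dberg and Eremenko \cite{GE} and by Toppila \cite{To}. The best published upper bound that we know for order $\rho$ is Chang's $O(r^{1+\rho/2+\eps})$, see \cite{Ch}.

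In space, Iversen's theorem is due to Fuglede \cite{Fu} and Carleson \cite{Ca} for subharmonic functions. Heinonen \cite{He} proved it for subsolutions of quasilinear equations, which covers quasiregular mappings. We know of no earlier length estimate for quasiregular mappings when $n\geq3$. In this paper we extend the theorem of Lewis, Rossi and Weitsman to these mappings and answer the question of Erd\H{o}s for them, using a single path.

\begin{theorem}\label{main}
Let $f:\R^n\to\R^n$ be $K$-quasiregular and of transcendental type. There is an asymptotic path $\Gamma$ such that
\[
\ell(r,\Gamma)\leq C(n,K)\,r\,(\log\log M(r,f))^{1-1/n}
\]
for all large $r$, $\log|f(x)|/\log|x|\to\infty$ along $\Gamma$, and $\int_\Gamma|f|^{-\lambda}ds<\infty$ for every $\lambda>0$.
\end{theorem}

For finite order this gives $\ell(r,\Gamma)=O(r(\log r)^{1-1/n})$, which is the correct order of magnitude.

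\begin{theorem}\label{sharp}
For each $n\geq2$ there is a quasiregular mapping $f:\R^n\to\R^n$ of transcendental type and finite order such that every asymptotic path $\Gamma$ satisfies
\[
\limsup_{r\to\infty}\frac{\ell(r,\Gamma)}{r(\log r)^{1-1/n}}>0.
\]
\end{theorem}

We deduce Theorem \ref{main} from a result on $\A$-subharmonic functions, where $\A$ is of $p$-Laplace type and $1<p<\infty$; see Section 2. Ordinary subharmonic functions are included. We put $M(r,u)=\max_{|x|=r}u(x)$. The constants in the next two statements depend only on $n$, $p$ and the ellipticity of $\A$.

\begin{theorem}\label{global}
Let $u$ be continuous, $\A$-subharmonic and unbounded above in $\R^n$. There is a path $\Gamma$ along which $u\to\infty$ and such that
\begin{equation}\label{length}
\ell(r,\Gamma)\leq Cr(\log M(r,u))^{1-1/n}
\end{equation}
for all large $r$. If $p>n-1$ and $M(r,u)/\log r\to\infty$, then $\Gamma$ can be chosen so that in addition $u(x)/\log|x|\to\infty$ along $\Gamma$ and $\int_\Gamma e^{-\lambda u}ds<\infty$ for every $\lambda>0$.
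\end{theorem}

There is also a local version, for which continuity is not needed.

\begin{theorem}\label{local}
Let $u\leq1$ be $\A$-subharmonic in a bounded open set $\Omega\subset\R^n$, and let $u(x_0)\geq\eps>0$. Then $x_0$ can be joined to $\partial\Omega$ by a path of length at most
\[
C|\Omega|^{1/n}\Big(\log\frac2\eps\Big)^{1-1/n}
\]
which lies, apart from its last point, in $\{x\in\Omega:u(x)\geq\eps/2\}$.
\end{theorem}

The earlier estimates of this kind, in \cite{LRW} for the plane and by Davis and Lewis \cite{DL} for space, concern the Laplacian and give a power of $1/\eps$. The exponent $1-1/n$ is best possible for every $\A$. We prove this, together with Theorem \ref{sharp}, in Section 5.

\section{Definitions and Notation}
We write $B(x,r)$ for an open ball, $B_r=B(0,r)$ and $S_r=\partial B_r$. The Lebesgue measure of $E$ is $|E|$, and $|A|$ is the operator norm of a matrix $A$. The letters $c$ and $C$ denote positive constants that may change from line to line, and $a\approx b$ means $ca\leq b\leq Ca$. Lengths of paths are counted with multiplicity.

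A continuous mapping $f\in W^{1,n}_{loc}(\R^n,\R^n)$ is $K$-\textit{quasiregular} if $|Df|^n\leq K\det Df$ almost everywhere. A non-constant quasiregular mapping of $\R^n$ is unbounded, see \cite{Ri}. If $f$ is of transcendental type then, by \cite[Lemma 3.4]{Be},
\begin{equation}\label{trans}
\log M(r,f)/\log r\to\infty.
\end{equation}

Let $\A:\R^n\times\R^n\to\R^n$ satisfy the standard assumptions of \cite[Chapter 3]{HKM}, without weights. Thus $\A(x,\xi)$ is measurable in $x$, and it is continuous, strictly monotone, odd and homogeneous of degree $p-1$ in $\xi$. Moreover
\[
\A(x,\xi)\cdot\xi\geq\nu_1|\xi|^p,\qquad|\A(x,\xi)|\leq\nu_2|\xi|^{p-1}
\]
with $\nu_1,\nu_2>0$. A function $u\in W^{1,p}_{loc}(\Omega)$ is a \textit{subsolution} if $\int\A(x,\nabla u)\cdot\nabla\varphi\leq0$ for all non-negative $\varphi\in C_0^\infty(\Omega)$, and then $-u$ is a \textit{supersolution}. The $\A$-\textit{subharmonic} functions are the upper semicontinuous functions, not identically $-\infty$ in any component, that obey the comparison principle with respect to continuous solutions.

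The following facts are contained in \cite[Chapters 7 and 14]{HKM}. A continuous function is $\A$-subharmonic exactly when it is a subsolution, and it then obeys the maximum principle. If $u$ is such a function and $D$ is a component of $\{u>t\}$, then $(u-t)\chi_D$ is again a continuous subsolution. On each relatively compact open subset, an arbitrary $\A$-subharmonic function is a decreasing limit of continuous subsolutions. Finally, if $f$ is $K$-quasiregular, then $\log^+|f|$ is a continuous subsolution for some $\A$ with $p=n$ and with $\nu_1,\nu_2$ depending only on $n$ and $K$.

Let $u$ be continuous in $\Omega$ and let $t>0$. For $x,y$ in the open set $\{u>t/2\}$, the \textit{inner distance} $d_t(x,y)\in[0,\infty]$ is the infimum of the lengths of the paths that join $x$ to $y$ in this set. The corresponding \textit{inner ball}
\[
E_t(y,L)=\{x\in\Omega:u(x)>t/2,\ d_t(x,y)<L\}
\]
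is an open subset of $B(y,L)$. On it the function $d_t(\cdot,y)$ is locally $1$-Lipschitz.

\section{Caccioppoli, Inner balls, and Tracts}
We need three standard estimates, see \cite[Chapter 3]{HKM}. If $u$ is a continuous subsolution in $\Omega$, $k\in\R$, and $\eta\geq0$ is Lipschitz with compact support in $\Omega$, then
\begin{equation}\label{cacc}
\int\eta^p|\nabla(u-k)_+|^p\leq C\int(u-k)_+^p|\nabla\eta|^p.
\end{equation}
If $w>0$ is a continuous supersolution in $B_{4r}$, then
\begin{equation}\label{logest}
\int_{B_{2r}}|\nabla\log w|^p\leq Cr^{n-p}.
\end{equation}
There is also $\kappa>0$ such that every continuous supersolution $w\geq0$ in $B_{4r}$ satisfies
\begin{equation}\label{harnack}
\frac1{|B_r|}\int_{B_r}w^\kappa\leq C\inf_{B_r}w^\kappa.
\end{equation}

Our main lemma says that an inner ball on which $u$ does not double is comparable in volume to a Euclidean ball of the same radius. The proof is De Giorgi's iteration, with cut-off functions that depend on the inner distance. Test functions of this kind are familiar from modulus estimates for conformal metrics and conformal mappings, see \cite[Lemma 3.2]{BKR} and \cite{KB}.

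\begin{lemma}\label{volume}
Let $u$ be a continuous subsolution in $\Omega$, $t>0$ and $u(y)\geq3t/4$. Suppose that the closure of $E=E_t(y,L)$ lies in $\Omega$ and that $u\leq2t$ on $E$. Then $|E|\geq cL^n$.
\end{lemma}
\begin{proof}
Write $d=d_t(\cdot,y)$, and for $j\geq0$ set
\[
r_j=\frac{1+2^{-j}}4L,\qquad k_j=\Big(\frac23-\frac{2^{-j}}{12}\Big)t,\qquad E_j=\{x\in E:d(x)<r_j,\ u(x)>k_j\}.
\]
The set $F=\{x\in E:d(x)\leq r_0,\ u(x)\geq k_0\}$ is compact. Indeed, a limit point $x$ of $F$ lies in $\Omega$ and has $u(x)\geq k_0>t/2$. Hence a ball about $x$ lies in $\{u>t/2\}$, which gives $d(x)\leq r_0$.

On $E$ let $\eta_j$ be the piecewise linear function of $d$ that equals $1$ for $d\leq r_{j+1}$ and $0$ for $d\geq r_j$. Then $|\nabla\eta_j|\leq2^{j+3}/L$. The function $w_j=\eta_j(u-k_j)_+$ is supported in $F$, so its extension by zero belongs to $W^{1,p}(\R^n)$. We may use $\eta_j$ in \eqref{cacc}, because multiplying it by a function in $C_0^\infty(E)$ that equals $1$ near $F$ changes neither side. Thus
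\[
\int|\nabla w_j|^p\leq C(2^jt/L)^p|E_j|.
\]
Now $w_j$ vanishes outside $E_j$, and $w_j\geq2^{-j}t/24$ on $E_{j+1}$. The Sobolev inequality in $W^{1,1}(\R^n)$ and H\"older's inequality give
\[
2^{-j}t\,|E_{j+1}|^{1-1/n}\leq C\int|\nabla w_j|\leq C2^jtL^{-1}|E_j|.
\]
So the numbers $Y_j=|E_j|/L^n$ satisfy $Y_{j+1}\leq C_0(4^jY_j)^{n/(n-1)}$. If $C_0Y_0^{1/(n-1)}\leq4^{-n}$, induction yields $Y_j\leq4^{-nj}Y_0\to0$. This is impossible, since all the $E_j$ contain a fixed neighborhood of $y$. Hence $Y_0\geq c$.
\end{proof}

The other two lemmas allow us to pass from one level of $u$ to a higher one. They carry over the classical arguments for a subharmonic function with two tracts, compare \cite{Ca} and \cite{Ta}.

\begin{lemma}\label{tracts}
Let $u$ be a continuous subsolution in $\R^n$. There is $t_*$ such that $u$ is unbounded on every component of $\{u>t\}$ whenever $t\geq t_*$.
\end{lemma}
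\begin{proof}
Call a component $D$ of a set $\{u>t\}$ exceptional if $u$ is bounded on $D$. In that case put $v=(u-t)\chi_D$ and $m=\sup v>0$. Applying \eqref{harnack} to $m-v$ we obtain
\[
m^\kappa\frac{|B_r\setminus D|}{|B_r|}\leq C\Big(m-\sup_{B_r}v\Big)^\kappa\to0\qquad\text{as }r\to\infty.
\]
Therefore any two exceptional components intersect, whatever their levels. If there is an exceptional $D$, take $t_*=\sup_Du$. Otherwise any $t_*$ will do.
\end{proof}

\begin{lemma}\label{near}
Let $p>n-1$. There is $C_1\geq1$ with the following property. Suppose that $u$ is a continuous subsolution in $\R^n$, $u(x)=t>0$, $|x|\leq r$ and $M(r,u)\geq2t$. Then a path in $\{u>3t/4\}\cap B_{C_1r}$ joins $x$ to a point where $u=2t$.
\end{lemma}
\begin{proof}
Let $R>r$, let $D$ be the component of $\{u>3t/4\}\cap B_R$ containing $x$, and assume that $u<2t$ on $D$. We have to bound $R/r$. The function $v=(u-3t/4)\chi_D$ is a subsolution in $B_R$. The maximum $m(s)=M(s,v)$ is non-decreasing and lies between $t/4$ and $5t/4$ for $r\leq s<R$. Each sphere $S_s$ with $r\leq s<R$ contains a point where $u\geq2t$, and $v$ vanishes at that point.

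Let $r\leq s<R/4$ and $\eps>0$, and put $w=m(4s)-v+\eps$ in $B_{4s}$. On each sphere $S_\varrho$ with $s<\varrho<2s$, the oscillation of $\log w$ is at least
\[
X=\log\frac{m(4s)+\eps}{m(4s)-m(s)+\eps}.
\]
Since $p>n-1$, Morrey's inequality on the sphere gives
\[
X^p\leq Cs^{p-n+1}\int_{S_\varrho}|\nabla\log w|^p
\]
for almost every such $\varrho$. Integrating in $\varrho$ and using \eqref{logest} we get $X\leq C$. Letting $\eps\to0$ shows that $m(s)\leq\theta m(4s)$, where $\theta=1-e^{-C}<1$. Consequently $1\leq5\theta^j$ whenever $4^jr<R$, and this bounds $R/r$.
\end{proof}

\section{Short paths when $u$ is $\A$-subharmonic}
The paths are built in stages, in each of which $u$ doubles. By Lemma \ref{volume} a long stage uses up volume, and different stages use essentially disjoint sets. We begin with the local theorem, where nothing more is needed.

\begin{proof}[Proof of Theorem \ref{local}]
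Assume first that $u$ is continuous, and relax the upper bound to $u\leq2$. Put $t_k=2^ku(x_0)$ and $\Omega_k=\{t_k/2<u<2t_k\}$. No point lies in more than two of these sets.

Suppose that $x_k$ has been found with $u(x_k)=t_k$. Let $L_k>0$ be the supremum of those $L$ for which $E_{t_k}(x_k,L)$ has its closure in $\Omega$ and is contained in $\Omega_k$. Lemma \ref{volume} gives $L_k^n\leq C|\Omega_k|$. If $E_{t_k}(x_k,2L_k)$ contains a point where $u\geq2t_k$, then a path in $\{u>t_k/2\}$ of length less than $2L_k$ joins $x_k$ to a point $x_{k+1}$ with $u(x_{k+1})=t_{k+1}$, and we continue. Otherwise the closure of this inner ball meets $\partial\Omega$, and we stop.

The process stops at some index $N\leq\log_2(2/\eps)$. We obtain paths in $\{u\geq\eps/2\}$ that start at $x_0$ and end arbitrarily close to $\partial\Omega$. By H\"older's inequality their lengths are at most
\[
2\sum_{k=0}^NL_k\leq C(N+1)^{1-1/n}\Big(\sum_{k=0}^N|\Omega_k|\Big)^{1/n}\leq C|\Omega|^{1/n}\Big(\log\frac2\eps\Big)^{1-1/n}.
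\]
The Arzel\`a--Ascoli theorem gives a limit path, which we stop when it first meets $\partial\Omega$.

In the general case take an open set $\Omega'\Subset\Omega$ containing $x_0$, and continuous subsolutions $u_i$ that decrease to $\max\{u,0\}$ near $\overline{\Omega'}$. The compact sets $\{u_i\geq2\}\cap\overline{\Omega'}$ decrease to the empty set, so $u_i\leq2$ in $\Omega'$ for large $i$. The first part gives paths from $x_0$ to $\partial\Omega'$ on which $u_j\geq\eps/2$ for all $j\leq i$. On a limit of these paths $u\geq\eps/2$. Finally let $\Omega'$ exhaust $\Omega$ and pass to a limit once more, using that $\{u\geq\eps/2\}$ is closed in $\Omega$.
\end{proof}

In the whole space a stage may travel far away and then return to $B_r$. To control such returns we pass to a minimal chain of inner balls.

\begin{lemma}\label{chain}
Let $u$ be a continuous subsolution in $\R^n$. Let $\alpha$ be a path in $\{u>3t/4\}$ from a point $x$ with $u(x)=t>0$ to a point where $u=2t$. Then there are points $y_0,\dots,y_N$ on $\alpha$ and inner balls $E_i=E_t(y_i,L_i)$ such that
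\begin{enumerate}
\item[(i)] $L_i=(1+|y_i|)/4$ for $i<N$, and $0<L_N\leq(1+|y_N|)/4$;
\item[(ii)] $|E_i|\geq cL_i^n$, $t/2<u<2t$ on $E_i$, and no point lies in more than two of the $E_i$;
\item[(iii)] $x$ is joined to a point where $u=2t$ by a path in $\{u>t/2\}$ made of pieces $\gamma_0,\dots,\gamma_N$, where $\gamma_i\subset B(y_i,2L_i)$ and $\gamma_i$ has length at most $3L_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta(y)$ be the $d_t$-distance from $y$ to $\{u\geq2t\}$. It is finite and continuous along $\alpha$, positive at $x$, and zero at the other end. Let $y^*$ be the first point of $\alpha$ with $\Delta(y^*)\leq(1+|y^*|)/4$. For $y$ on the subarc from $x$ to $y^*$ put
\[
L(y)=\min\{\Delta(y),(1+|y|)/4\}>0,\qquad E(y)=E_t(y,L(y)).
\]
Then $u<2t$ on $E(y)$, and $|E(y)|\geq cL(y)^n$ by Lemma \ref{volume}.

The open sets $E(y)$ cover the connected subarc. Hence there are points $y_0=x,\dots,y_N=y^*$ on it such that consecutive sets $E_i=E(y_i)$ intersect. Choose them with $N$ minimal. Then $E_i\cap E_j=\emptyset$ for $|i-j|\geq2$, and $y_i\neq y^*$ for $i<N$. This proves (i) and (ii), with $L_i=L(y_i)$.

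For (iii), join each $y_i$ to $y_{i+1}$ through a point of $E_i\cap E_{i+1}$, by arcs in $\{u>t/2\}$ shorter than $L_i$ and $L_{i+1}$ respectively. Since $L_N=\Delta(y_N)$, we can finish with an arc shorter than $2L_N$ from $y_N$ to $\{u=2t\}$. Let $\gamma_i$ consist of the one or two arcs issuing from $y_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Take $t_*$ from Lemma \ref{tracts}. Choose $x_0$ with $t_0=u(x_0)\geq2\max\{1,t_*\}$, and let $t_k=2^kt_0$. Given $x_k$ with $u(x_k)=t_k$, Lemma \ref{tracts} provides a path $\alpha_k$ in $\{u>3t_k/4\}$ from $x_k$ to $\{u=2t_k\}$. Lemma \ref{chain} replaces it by a path $\Gamma_k$, whose endpoint we call $x_{k+1}$. Let $\Gamma$ run through $\Gamma_0,\Gamma_1,\dots$ in turn. As $u>t_k/2$ on $\Gamma_k$, we have $u\to\infty$ along $\Gamma$, and so $\Gamma$ tends to infinity.

Each piece of $\Gamma$ comes with a center $y$, a radius $L$ and an inner ball $E$. By (ii) and the choice of the $t_k$, no point lies in more than four of these inner balls. Call the last piece of each $\Gamma_k$ \textit{terminal}, and the others \textit{ordinary}.

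An ordinary piece with $2^j\leq1+|y|<2^{j+1}$ has $E\subset B_{2^{j+2}}$ and $|E|\geq c2^{jn}$. So for each $j$ there are at most $C$ such pieces in all of $\Gamma$. Summing a geometric series, we find that
\begin{equation}\label{ordinary}
\sum_{\text{ordinary},\ |y|\leq R}L\leq CR,\qquad R\geq1.
\end{equation}

Now let $r$ be large. If a piece meets $B_r$, then $|y|\leq r+(1+|y|)/2$, whence $|y|\leq3r$ and $E\subset B_{4r}$. By \eqref{ordinary} the ordinary pieces contribute at most $Cr$ to $\ell(r,\Gamma)$. If $\Gamma_k$ meets $B_r$, then $2^k\leq t_k/2<M(r,u)$. Thus the number $J$ of terminal pieces that meet $B_r$ is at most $1+\log_2M(r,u)$. Summing over these pieces we get
\[
\sum L\leq J^{1-1/n}\Big(\sum L^n\Big)^{1/n}\leq CJ^{1-1/n}|B_{4r}|^{1/n},
\]
and \eqref{length} follows.

Assume finally that $p>n-1$ and $M(r,u)/\log r\to\infty$. Let $r_k$ be the least $r\geq1+|x_0|$ with $M(r,u)\geq2t_k$. Then $r_k$ is non-decreasing and $\log r_k=o(t_k)$. This time choose $\alpha_k$ by Lemma \ref{near}, with $r=\max\{|x_k|,r_k\}$. By (i) and (iii), $\Gamma_k$ lies in the ball of radius $2C_1\max\{|x_k|,r_k\}$ about the origin. By induction
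\[
\Gamma_k\subset B_{R_k},\qquad\text{where}\quad R_k=(2C_1)^{k+1}r_k\quad\text{and}\quad\log R_k=o(t_k).
\]
Since $u>t_k/2$ on $\Gamma_k$, we conclude that $u(x)/\log|x|\to\infty$ along $\Gamma$. By \eqref{ordinary} and (i) the length of $\Gamma_k$ is at most $CR_k$. Hence, for every $\lambda>0$,
\[
\int_\Gamma e^{-\lambda u}ds\leq C\sum_kR_ke^{-\lambda t_k/2}<\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{global} to $u=\log^+|f|$. Here $p=n$, and the growth condition is \eqref{trans}.
\end{proof}

\section{Examples with only long paths}
Both of our examples live in a thin tube that winds through a cube. For even $m$, let $\Pi_m$ be a simple polygonal path with unit edges that starts at $0$, visits all points of $\{0,\dots,m-1\}^n$, and ends at $(m-1)e_1$. To get one, run through the layers $x_1=0,1,\dots,m-1$ along a fixed zigzag path, alternately forwards and backwards.

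We first show that Theorem \ref{local} is sharp for $\Omega=B_1$. Put $w=1/(2nm)$ and continue $w\Pi_m$ along the first axis to $2e_1$. Let $V$ be the open $w/4$-neighborhood of this path in the maximum norm, and let $F=\overline B(2e_1,w/8)$. Let $u$ be the continuous function that is $0$ outside $V$, is $1$ on $F$, and is a solution in the regular domain $V\setminus F$. Then $0\leq u\leq1$, and $u$ is a subsolution in $B_1$ and a supersolution in $V$. Using \eqref{harnack} along a chain of $Cm^n$ balls we get $u(0)\geq\exp(-Cm^n)$. On the other hand, a path in $V$ from $0$ to $S_1$ has to run along the middle half of each edge of $w\Pi_m$, and so its length is at least $cm^{n-1}$.

For Theorem \ref{sharp} we need a quasiregular mapping that is bounded outside a prescribed tube. We shall take a bounded mapping and add to it, inside the tube, a rapidly oscillating term. The model for this term is a quasiregular mapping that equals the identity in one half-space and grows like a Zorich map in the other. For $n=3$ such a mapping was constructed by Nicks and Sixsmith \cite[Theorem 5]{NS}. We obtain one in every dimension by composing planar maps. The map $P$ below is a version of the sine of Bergweiler and Eremenko \cite{BE}.

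\begin{lemma}\label{model}
There is a locally Lipschitz map $h:\R^n\to\R^n$ such that $h(x)=0$ for $x_n\leq0$ and $|h(x)|\leq Ce^{x_n}$, and such that for almost every $x$ the matrix $I+Dh(x)$ has positive determinant and all its singular values are $\approx1+e^{x_n}$.
\end{lemma}
\begin{proof}
Call a map of a strip or slab \textit{regular} if it is Lipschitz and its Jacobian has a positive essential lower bound. By the area formula, preimages of null sets under a regular map are null. Hence the chain rule holds almost everywhere for compositions of regular maps, and these compositions are regular. Let $\|\cdot\|$ be the maximum norm.

\textit{Step 1: a periodic map.} Put $q(y)=(\sin y,\cos y)/\|(\sin y,\cos y)\|$. Let $P$ be a sense-preserving bi-Lipschitz map of $[-\pi/2,\pi/2]\times[0,1]$ onto $[-1,1]\times[0,1]$ with $P(y,1)=q(y)$. It is obtained by extending a bi-Lipschitz boundary correspondence radially. The other three sides of the rectangle go into the horizontal axis. Extend $P$ to $\R\times[-1,1]$ by repeated reflection in these sides, reflecting the image in the axis. For $t\geq1$ set $P(y,\pm t)=tP(y,\pm1)$.

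Then $P$ is $2\pi$-periodic in $y$. For $t\geq1$ we have $P(y,t)=tq(y)$, with Jacobian $t|q|^2$. So $P$ is regular on each horizontal strip, and
\begin{equation}\label{norm}
\max\{1,\|P(y,t)\|\}=\max\{1,|t|\}.
\end{equation}
For small $\eps>0$, the map $P^\eps(y,t)=P(y,t)+(\eps y,0)$ is regular on $\{|t|\leq2n\}$.

Write the points of $\R^n$ as $(y,t)$ with $y\in\R^{n-1}$. Let $P_j^\eps$ act as $P^\eps$ on the pair $(y_j,t)$ and fix the other coordinates. The map $\Sigma=P_1^0\circ\dots\circ P_{n-1}^0$ is periodic in each $y_j$ and regular on $\{|t|\leq2n\}$, and
\[
P_1^\eps\circ\dots\circ P_{n-1}^\eps(y,t)=\Sigma(y,t)+(\eps y,0).
\]
Repeated use of \eqref{norm} gives $\|\Sigma(y,t)\|=t$ for $t>1$.

By Fubini's theorem we can fix $t^*\in(2n-1,2n)$ so that, for almost every $y$, the map $\Sigma$ is differentiable at $(y,t^*)$ with Jacobian at least $c$. At such a point choose $e\in\{\pm e_1,\dots,\pm e_n\}$ with $e\cdot\Sigma=t^*$. The function $e\cdot\Sigma-t$ has a local maximum there, so $e\cdot\partial_{y_j}\Sigma=0$ and $e\cdot\partial_t\Sigma=1$. It follows that
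\begin{equation}\label{star}
\det[D_y\Sigma,\Sigma]=t^*\det D\Sigma\geq c\qquad\text{at almost every point }(y,t^*).
\end{equation}

\textit{Step 2: a planar interpolation.} Let $1\leq a\leq2n-3$. We claim that for small $\eps$ there is a regular map $Q:\R\times[a,a+2]\to\R\times[-2n,2n]$ such that $Q(y,t)-(\eps y,0)$ is $2\pi$-periodic in $y$ and
\begin{equation}\label{ends}
Q(y,a)=(\eps y,a),\qquad Q(y,a+2)=P^\eps(y,a+2).
\end{equation}
We use complex notation and define $Q$ on three strips. These are then stacked by increasing affine changes of the vertical variable $s$.

The first strip is $-4\leq s\leq s_\eps=\log(1/(4\eps))$. With $z=y+is$ put
\[
G(z)=z+i\min\{1,s+4\}e^{-iz}.
\]
For $s\leq-3$ we have $|DG-I|\leq2e^{-3}$. For $s>-3$ the map $G$ is holomorphic, and $G'=1+e^{-iz}$ has only simple zeros, at the odd multiples $z_k$ of $\pi$. Let $\psi(z)=z_k+(z-z_k)|z-z_k|^{-1/2}$ in the discs $|z-z_k|<1$, and $\psi(z)=z$ elsewhere. In these discs the singular values of $D\psi$ are $\approx|z-z_k|^{-1/2}$, while $|G'\circ\psi|\approx|z-z_k|^{1/2}$. Hence $\eps(G\circ\psi+4i)+ia$ is regular. On the lower edge it equals $\eps y+ia$. On the upper edge it has the form
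\begin{equation}\label{loops}
\eps y+i\beta+R(\sin y+i\cos y),
\end{equation}
with $R=1/4$ and $\beta=a+\eps(4+s_\eps)\leq a+1/4$.

The other two strips are $0\leq s\leq1$, and on them we use \eqref{loops} with $\beta$ and $R$ affine in $s$. On the second strip $\beta$ decreases to $0$ and $R$ increases to $a+1$. On the third, $\beta=0$ and $R$ increases to $(a+2)|q(y)|$. Without the term $\eps y$, the Jacobian is $R(\partial_sR+\partial_s\beta\cos y)\geq1/8$ in both cases. The derivatives are bounded independently of $\eps$, so both maps are regular for small $\eps$. The claim follows.

\textit{Step 3: gluing.} Put $a_j=2j-1$. Let $Q_j$ act on $(y_j,t)$ as the map $Q$ with $a=a_j$. For $0\leq j\leq n-1$, let $I_j$ be the linear map that multiplies $y_{j+1},\dots,y_{n-1}$ by $\eps$ and fixes the other coordinates. Define
\[
g(y,t)=\begin{cases}
I_0(y,t),&t\leq1,\\
P_1^\eps\circ\dots\circ P_{j-1}^\eps\circ Q_j\circ I_j(y,t),&a_j\leq t\leq a_{j+1},\quad1\leq j\leq n-1,\\
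(\eps y,0)+\Sigma(y,t),&a_n\leq t\leq t^*,\\
(\eps y,0)+e^{t-t^*}\Sigma(y,t^*),&t\geq t^*.
\end{cases}
\]
By \eqref{ends} the formulas agree on the common hyperplanes. For small $\eps$ the map $g$ is regular on $\{t\leq t^*\}$, and $g(y,t)-(\eps y,0)$ is periodic in each $y_j$. For $t>t^*$, the matrix $e^{t^*-t}Dg$ differs by at most $\eps$ from the bounded matrix in \eqref{star}. So if $\eps$ is small, it has positive determinant and singular values $\approx1$. Fix such an $\eps$ and put $h(x)=I_0^{-1}g(x)-x$.
\end{proof}

The bounded mapping comes from the following result on immersions, see \cite{Hi} and \cite{Ph}.

\begin{hthm}
Let $Y$ be a connected non-compact smooth $n$-manifold without boundary. Every trivialization $TY\to\R^n$ of its tangent bundle is homotopic, through trivializations, to the differential of an immersion $Y\to\R^n$.
\end{hthm}

\begin{lemma}\label{base}
Let $0<\eta<1/2$, $b(x)=1/(1+|x|)$, and
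\[
U_\eta=B_\eta\cup\bigcup_{j\in\mathbb Z}B(16^je_1,16^j\eta).
\]
There are a bounded smooth map $\phi:\R^n\to\R^n$ and a smooth matrix field $W$ on $\R^n$ with $D\phi=W$ outside $U_\eta$, such that $\det W>0$, the singular values of $W$ are $\approx b$, $|DW|\leq Cb^2$ and $|D\phi|\leq Cb$.
\end{lemma}
\begin{proof}
Let $X$ be the compact manifold obtained from $\R^n\setminus\{0\}$ by identifying $x$ with $16x$. The field $W_0(x)=|x|^{-1}I$ trivializes $TX$. Remove the class of $e_1$ from $X$. On what remains, Hirsch's theorem gives an immersion $\phi_0$ and a smooth family of trivializations $W_\lambda$, $0\leq\lambda\leq1$, from $W_0$ to $W_1=D\phi_0$.

Take a smooth function $\chi:X\to[0,1]$ that vanishes near the class of $e_1$ and equals $1$ outside the image of $B(e_1,\eta/2)$. Put $\phi=\chi\phi_0$ and $W(x)=W_{\chi(x)}(x)$. These are smooth on all of $X$. Their lifts to $\R^n\setminus\{0\}$ satisfy $\phi(16x)=\phi(x)$ and $W(16x)=W(x)/16$, which gives the estimates away from the origin.

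The fields $W_{\lambda\chi(x)}(x)$ deform $W_0$ to $W$. Hence the restriction of $W$ to a sphere about the origin is null-homotopic among matrices of positive determinant. We can therefore modify $W$ inside $B_\eta$ so that it is smooth there with positive determinant. Finally cut $\phi$ off near the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
\textit{The tube.} For $k\geq1$ let
\[
m_k=2^k,\qquad R_k=16^{m_k^n},\qquad w_k=R_k/m_k,\qquad H_k=4R_ke_1+[0,R_k]^n.
\]
Start with the ray $\{\lambda e_1:\lambda\geq-1\}$. For each $k$, insert the polygon $4R_ke_1+w_k\Pi_{m_k}$ in place of the segment between its endpoints. Round each corner within distance $w_k/4$ of its vertex, using one fixed smooth convex profile scaled by $w_k$. Let $\gamma(\sigma)$, $\sigma\geq0$, be the resulting curve, parametrized by arc length.

The function
\[
\rho_0(x)=\min\Big\{1+|x|,\ \inf_k\big(w_k+\operatorname{dist}(x,H_k)\big)\Big\}
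\]
is $1$-Lipschitz and equals $w_k$ on $H_k$. On the ray, outside the intervals $2R_k<x_1<8R_k$, it is $\approx1+|x|$. Smoothing $\rho_0\circ\gamma$ on its own scale, we get a function $\rho(\sigma)\approx\rho_0(\gamma(\sigma))$ with
\[
|\rho'|+\rho|\rho''|+\rho|\gamma''|+\rho^2|\gamma'''|\leq C.
\]
Disjoint edges of the $k$th polygon are at least $w_k$ apart, and $\gamma$ follows the axis between the cubes. Hence
\begin{equation}\label{chord}
|\gamma(\sigma_1)-\gamma(\sigma_2)|\geq c\min\{|\sigma_1-\sigma_2|,\ \rho(\sigma_1)+\rho(\sigma_2)\}.
\end{equation}

Let $N_1,\dots,N_{n-1},\gamma'$ be a positively oriented orthonormal frame along $\gamma$ with $N_i'=-(N_i\cdot\gamma'')\gamma'$. For a small $\delta>0$ introduce the parameter $s=\int_0^\sigma(\delta\rho)^{-1}$, and set
\[
\Phi(v,s)=\gamma+\delta\rho\sum_{i=1}^{n-1}v_iN_i,\qquad v\in\R^{n-1},\quad|v|<2,\quad s>0.
\]
Then
\begin{equation}\label{Phi}
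D\Phi=\delta\rho\,\big([N_1,\dots,N_{n-1},\gamma']+O(\delta)\big),\qquad|D^2\Phi|\leq C\rho.
\end{equation}
For small $\delta$ the map $\Phi$ is injective. Indeed, if $\Phi(v,s_1)=\Phi(\tilde v,s_2)$, then \eqref{chord} gives $|\sigma_1-\sigma_2|\leq C\delta\rho(\sigma_1)$. On the convex part of the cylinder between $s_1$ and $s_2$, the matrix $D\Phi/(\delta\rho(\sigma_1))$ is then within $O(\delta)$ of a fixed rotation, so the two points coincide.

Fix such a $\delta$, small enough also that $\gamma$ passes the origin with $s>3$ and that $2\delta\rho\leq(1+|\gamma|)/4$. From now on constants may depend on $\delta$. Let $T$ be the image of $\Phi$, and let $T_0=\Phi(\{|v|<1/2,\ s>2\})$. The points $0$ and $16^je_1$ lie on $\gamma$, and $\rho\approx1+|x|$ there. So we can fix $\eta$ with $U_\eta\subset T_0$.

We also have
\begin{equation}\label{slog}
s\leq C\log r\qquad\text{if }|\Phi(v,s)|\leq r\text{ and }r\geq2.
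\end{equation}
To see this, note that the part of $\gamma$ up to the parameter $s$ lies in $B_{Cr}$. The arc with $2R_k<x_1<8R_k$ adds at most $C(\log m_k+m_k^n)\leq C\log R_k$ to $s$, and the numbers $\log R_k$ grow geometrically. The rest of the curve adds at most $C\log r$.

\textit{The mapping.} Define $\tau:T\to\R^n$ by
\[
\tau(\Phi(v,s))=e^s\,\frac{(2v,1-|v|^2)}{1+|v|^2}-2e_n.
\]
By \eqref{Phi}, $D\tau$ has positive determinant and singular values $\approx e^s/\rho$, and $|D^2\tau|\leq Ce^s/\rho^2$. On $T_0$ we have $\tau_n\geq\frac35e^2-2>1$. The set $\{\tau_n\geq0\}$ is contained in $\Phi(\{|v|\leq1,\ s\geq\log2\})$, which is closed in $\R^n$.

Take $h$, $\phi$ and $W$ from Lemmas \ref{model} and \ref{base}, and put $A=W(D\tau)^{-1}$ in $T$. Since $b\rho\leq C$,
\[
|A|\leq C,\qquad|DA|\leq Cb^2\rho e^{-s}+Cbe^{-s}\leq Cb.
\]
For a large number $\Lambda$ define
\[
f=\phi+\Lambda^{-1}A\,h(\Lambda\tau)\quad\text{in }T,\qquad f=\phi\quad\text{outside }T.
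\]
The added term vanishes near $\partial T$, so $f$ is locally Lipschitz. Outside $T$ we have $Df=W$. Almost everywhere in $T$,
\[
Df=A\big(I+Dh(\Lambda\tau)\big)D\tau+(D\phi-W)+\Lambda^{-1}(DA)\,h(\Lambda\tau).
\]
Write $\mu=b\,(1+e^{\Lambda\tau_n})$. The first term has positive determinant and singular values $\approx\mu$. The second vanishes outside $T_0$, and on $T_0$ its norm is at most $Cb\leq Ce^{-\Lambda}\mu$. The third has norm at most $C\mu/\Lambda$. None of these constants depends on $\Lambda$. Fix $\Lambda$ so large that the last two terms together have norm less than half the least singular value of the first. Then $f$ is quasiregular.

By \eqref{slog} we have $\log M(r,f)\leq C+\Lambda r^C$, so $f$ has finite order. Being non-constant, $f$ is unbounded. But it is bounded outside $T$, and in particular along the negative first axis. So $f$ is of transcendental type.

\textit{The paths.} Let $\Gamma$ be an asymptotic path of $f$. From some point on it stays in $T$, and $s\to\infty$ along it. Hence for all large $k$ it crosses from end to end the part of $T$ that surrounds the $k$th polygon. This part lies in $B_{CR_k}$. By \eqref{Phi}, the length of a path in $T$ is at least $c$ times the variation of $\sigma$ along it. Therefore
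\[
\ell(CR_k,\Gamma)\geq cw_km_k^n=cR_km_k^{n-1}\geq cR_k(\log R_k)^{1-1/n}
\]
for all large $k$, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} W. Bergweiler, Fixed points of composite entire and quasiregular maps, \textit{Ann. Acad. Sci. Fenn. Math.} 31 (2006), 523--540.
\bibitem{BE} W. Bergweiler and A. Eremenko, Dynamics of a higher dimensional analog of the trigonometric functions, \textit{Ann. Acad. Sci. Fenn. Math.} 36 (2011), 165--175.
\bibitem{BKR} M. Bonk, P. Koskela and S. Rohde, Conformal metrics on the unit ball in Euclidean space, \textit{Proc. London Math. Soc.} (3) 77 (1998), 635--664.
\bibitem{Ca} L. Carleson, Asymptotic paths for subharmonic functions in $R^n$, \textit{Ann. Acad. Sci. Fenn. Ser. A I Math.} 2 (1976), 35--39.
\bibitem{Ch} K.-H. Chang (Zhang Guanghou), Asymptotic values of entire and meromorphic functions, \textit{Sci. Sinica} 20 (1977), 720--739.
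\bibitem{DL} B. Davis and J. L. Lewis, Paths for subharmonic functions, \textit{Proc. London Math. Soc.} (3) 48 (1984), 401--427.
\bibitem{Fu} B. Fuglede, Asymptotic paths for subharmonic functions, \textit{Math. Ann.} 213 (1975), 261--274.
\bibitem{GE} A. A. Gol'dberg and A. E. Eremenko, On asymptotic curves of entire functions of finite order, \textit{Math. USSR Sbornik} 37 (1980), 509--533.
\bibitem{HL} W. K. Hayman and E. F. Lingham, \textit{Research Problems in Function Theory}, Fiftieth Anniversary Edition, Springer, 2019.
\bibitem{He} J. Heinonen, Asymptotic paths for subsolutions of quasilinear elliptic equations, \textit{Manuscripta Math.} 62 (1988), 449--465.
\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \textit{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.
\bibitem{Hi} M. W. Hirsch, On imbedding differentiable manifolds in euclidean space, \textit{Ann. of Math.} (2) 73 (1961), 566--571.
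\bibitem{Hu} A. Huber, On subharmonic functions and differential geometry in the large, \textit{Comment. Math. Helv.} 32 (1957), 13--72.
\bibitem{KB} P. Koskela and S. Benedict, Intrinsic Hardy-Orlicz spaces of conformal mappings, arXiv preprint, 2014.
\bibitem{LRW} J. Lewis, J. Rossi and A. Weitsman, On the growth of subharmonic functions along paths, \textit{Ark. Mat.} 22 (1984), 109--119.
\bibitem{NS} D. A. Nicks and D. J. Sixsmith, Periodic domains of quasiregular maps, \textit{Ergodic Theory Dynam. Systems} 38 (2018), 2321--2344; arXiv:1509.06723.
\bibitem{Ph} A. Phillips, Submersions of open manifolds, \textit{Topology} 6 (1967), 171--206.
\bibitem{Ri} S. Rickman, \textit{Quasiregular Mappings}, Springer, 1993.
\bibitem{Ta} M. N. M. Talpur, On the growth of subharmonic functions on asymptotic paths, \textit{Proc. London Math. Soc.} (3) 32 (1976), 193--198.
\bibitem{To} S. Toppila, On the length of asymptotic paths of entire functions of order zero, \textit{Ann. Acad. Sci. Fenn. Ser. A I Math.} 5 (1980), 13--15.
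\end{thebibliography}
\end{document}
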